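# Global weak solutions of the p-Laplacian wave equation and other scalar quasilinear wave equations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that $w''=\Delta_p w$ has a global weak solution for every initial datum of finite energy, for every $p\in(1,\infty)$ with $p\ne2$, in every dimension and on every open set. The same holds for $w''=\operatorname{div}DW(\nabla w)$ with a general energy $W$ of $p$-growth, convex or not. The solution is continuous in the energy space, and its energy increases by no more than any prescribed amount. For strictly convex $W$ we also construct, for every datum, a solution that conserves energy exactly outside one arbitrarily short time interval. This solution satisfies an averaged energy inequality, which implies weak–strong uniqueness.

## 1. Introduction

Let $\Omega\subset\mathbb R^n$ be any nonempty open set, $n\ge1$. We study
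$$w''=\operatorname{div}DW(\nabla w)\ \text{ in }(0,\infty)\times\Omega,\qquad w(0)=w_0,\quad w'(0)=w_1,\tag{1}$$
for a scalar function $w$ with zero boundary values. The model case $W(A)=|A|^p/p$ gives $w''=\Delta_pw$.

Serra and Tilli [1, §7, Example 4] asked whether De Giorgi's minimization method solves this equation, noting that this would settle the long-standing question of global existence of weak solutions; see also [2]. We settle the existence question by a different method.

### Previous results

For $n=1$, compensated compactness gives global weak solutions under hyperbolicity and nonlinearity conditions on $W$ (DiPerna [3], Lin [4], Shearer [5]). For the one-dimensional $p$-Laplacian there are local strong solutions [6], and global weak solutions for monotone data [7]. For nonconvex $W$ and $n=1$, Kim and Koh [8] constructed local weak solutions from smooth data.

For $n\ge2$ and large data, the known results give local smooth solutions in the nondegenerate case [9], global measure-valued or energy-variational solutions [10, 11, 12], and global weak solutions after adding strong damping [13]. Convex integration has produced non-uniqueness in elastodynamics for special data [14]. To our knowledge, global existence of weak solutions for arbitrary data was open for the model equation for every $n\ge2$ and $p\neq2$.

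### Results

Fix $p\in(1,\infty)$ with $p\ne2$, and let $p'=p/(p-1)$. Put $\kappa=1$ if $|\Omega|<\infty$ and $\kappa=0$ otherwise. We assume that $W\in C^1(\mathbb R^n)$, that $W(0)=0$, and that
$$A\cdot DW(A)\ge c|A|^p-C\kappa,\qquad |DW(A)-DW(B)|\le C(\kappa+|A|+|B|)^{p-1-\alpha}|A-B|^\alpha\tag{W}$$
for some $c,C>0$ and $0<\alpha\le\min\{1,p-1\}$. Examples are $|A|^p/p$ and $\sum_i|A_i|^p$. When $|\Omega|<\infty$, further examples are $|A|^4+|A|^2$ and the nonconvex energy $|A|^4-|A|^2$.

Let $V$ be the completion of $C_c^\infty(\Omega)$ in the norm $\|u\|_2+\|\nabla u\|_p$. A *global weak solution* is a distributional solution of (1) with
$$w\in L^\infty_{\rm loc}([0,\infty);V),\qquad w'\in L^\infty_{\rm loc}([0,\infty);L^2).\tag{2}$$
The pair $(w,w')$ is then weakly continuous in $V\times L^2$. Thus the initial conditions make sense, and the energy
$$E_w(t)=\int_\Omega\tfrac12|w'(t)|^2+W(\nabla w(t))\,dx$$
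is defined for every $t$. We write $E_0$ for the energy of the data.

**Theorem A.** *Assume (W). For every $(w_0,w_1)\in V\times L^2$ and every $\varepsilon>0$, problem (1) has a global weak solution such that*
$$(w,w')\in C([0,\infty);V\times L^2),\qquad E_w(t)\le E_w(s)+\varepsilon\quad\text{for all }0\le s\le t.$$

**Theorem B.** *Assume in addition that $W\ge0$ is strictly convex. For every $(w_0,w_1)\in V\times L^2$ and every $\varepsilon>0$, there are a global weak solution $w$ and a time $T_0\in[0,\infty]$ with the following properties.*

1. *The averaged energy inequality holds:*
$$\int_0^t(t-s)\bigl(E_w(s)-E_0\bigr)\,ds\le0\qquad\text{for all }t\ge0.\tag{3}$$
2. *$E_w(t)=E_0$ for all $t\notin[T_0,T_0+\varepsilon]$, and $|E_w(t)-E_0|\le\varepsilon$ for all $t\ne T_0$.*
3. *$(w,w')$ is strongly continuous in $V\times L^2$ at $t=0$ and at every $t\ne T_0$.*

*Moreover, for a dense set of data in $V\times L^2$ there are infinitely many strongly continuous global weak solutions with $E_w\equiv E_0$.*

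Inequality (3) forces a weak solution to coincide with a strong solution as long as the latter exists (Proposition 14).

We do not decide whether De Giorgi's limit is itself a solution. We also do not prove $E_w(t)\le E_0$ at each time in the exceptional interval, or a local entropy inequality.

### Method

The proof of Theorem A uses no compactness. We first add a small dry friction. It bounds the length of the curve $t\mapsto\nabla w(t)$ in $L^p$, and so yields global approximate solutions whose stress error is small uniformly in time. We then remove this error by convex integration. The condition $p\ne2$ makes it possible to produce any small stress at a small cost in energy.

For Theorem B we compute the relaxed energy. It is the sum of a convex function and a div–curl term, and it becomes convex after two integrations in time.

The use of laminates follows Müller and Šverák [15], and the Baire argument with prescribed energy follows De Lellis and Székelyhidi [16]. Convex integration was used as an existence method for the Euler equations by Wiedemann [17]. Demmel and Wiedemann [18] obtained admissible Euler solutions by averaging a subsolution with a restarted one, a device we also use in Section 7. Their pointwise energy constraint is convex. Ours is not, which is the reason for the form of (3).

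## 2. Subsolutions

Assumption (W) implies, with new constants,
$$|DW(A)|\le C(\kappa+|A|^{p-1}),\qquad c|A|^p-C\kappa\le W(A)\le C(\kappa+|A|^p).$$
For $z=(v,F,\sigma)\in Z:=\mathbb R\times\mathbb R^n\times\mathbb R^n$, put
$$N(z)=v^2+|F|^p+|\sigma|^{p'},\qquad Q(z)=v^2-F\cdot\sigma,$$
$$R(z)=\sigma-DW(F),\qquad e_0(z)=\tfrac12v^2+W(F),\qquad\Gamma=\{R=0\}.$$
Let $Y=L^2\times L^p\times L^{p'}$, with the sum norm, and let $E(z)=\int_\Omega e_0(z)\,dx$. By (W) and Hölder's inequality, $E$ is Lipschitz and $R:Y\to L^{p'}$ is uniformly continuous on bounded subsets of $Y$.

A *subsolution* is a pair $(w,\sigma)$ such that $w$ satisfies (2), $\sigma\in L^\infty_{\rm loc}([0,\infty);L^{p'})$, and $w''=\operatorname{div}\sigma$. We usually refer to it by its state $z=(w',\nabla w,\sigma)$. If $R(z)=0$, then $w$ is a weak solution.

For a subsolution, $(w,w')$ is locally Lipschitz in $L^2\times V'$, hence weakly continuous in $V\times L^2$. Subsolutions can therefore be concatenated at any time at which their values of $(w,w')$ agree. With $\Sigma(t)=\int_0^t(t-s)\sigma(s)\,ds$ we have
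$$w(t)=w_0+tw_1+\operatorname{div}\Sigma(t).\tag{4}$$

This identity lets us glue subsolutions. Let $(\chi_j)$ be a smooth locally finite partition of unity on $(0,\infty)$, and let $(w^j,\Sigma^j)$ satisfy (4) near $\operatorname{supp}\chi_j$, with states $z^j$. Then $(\sum\chi_jw^j,\sum\chi_j\Sigma^j)$ satisfies (4). Its state is
$$\sum_j\chi_jz^j+\sum_j\Bigl(\chi_j'(w^j-w),\ 0,\ 2\chi_j'(\Sigma^j-\Sigma)'+\chi_j''(\Sigma^j-\Sigma)\Bigr).\tag{5}$$
Here $(w,\Sigma)$ can be any reference pair, since $\sum\chi_j'=\sum\chi_j''=0$.

**Lemma 1 (regularization).** *Let $z$ be a subsolution, and let $\gamma$ be continuous with $0<\gamma(t)\le t/2$ for $t>0$. There are a subsolution $\tilde z\in C((0,\infty);Y)$ with the same data, and absolutely continuous probability measures $\pi_t$ on $[t-\gamma(t),t+\gamma(t)]$, such that for all $t>0$*
$$\Bigl\|\tilde z(t)-\int z\,d\pi_t\Bigr\|_Y\le\gamma(t),\qquad\int_0^t\|\tilde z-z\|_Y\,ds\le\int_0^t\gamma\,ds.$$
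*In particular, if $z$ has an essential limit in $Y$ at $t=0$, then $\tilde z$ extends continuously to $0$ with that value.*

*Proof.* Take $\operatorname{supp}\chi_j\subset[2^j,2^{j+2}]$, $j\in\mathbb Z$. Let $(w^j,\Sigma^j)$ be the time mollification of $(w,\Sigma)$ by an even kernel of width $h_j$. Such a mollification preserves (4).

The functions $w$, $\Sigma$ and $\Sigma'$ are locally Lipschitz in $L^2$, $L^{p'}$ and $L^{p'}$ respectively. For small $h_j$, the second sum in (5) therefore has norm at most $\gamma(t)/2$, and the first has the form $\int z\,d\pi_t$. We may also require
$$\int\chi_j\|z^j-z\|_Y\,dt\le\tfrac12\int_{2^{j-1}}^{2^j}\gamma\,dt.$$
Both estimates follow. The data are unchanged, by the first estimate and weak continuity. ∎

## 3. Approximate solutions by dry friction

**Lemma 2.** *For all data and all $\delta>0$, there is a subsolution with $(w,w')\in C([0,\infty);V\times L^2)$, with $E_w$ nonincreasing, and with $\|R(z(t))\|_{p'}\le2\delta$ for a.e. $t$.*

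*Proof.* Choose $S\in C_c^\infty(\Omega;\mathbb R^n)$ with $\|S-DW(\nabla w_0)\|_{p'}\le\delta/4$. Set $\Psi(v)=\delta\|\nabla v\|_p$ on $V$ and $\Psi=+\infty$ on $L^2\setminus V$. This functional is convex and has dense domain. It is lower semicontinuous on $L^2$ because $V$ is reflexive.

The existence theorem for convex gradient flows [19, Théorème 3.6] gives $v\in C([0,\infty);L^2)\cap H^1_{\rm loc}((0,\infty);L^2)$ with
$$v(0)=w_1,\qquad\xi:=\operatorname{div}S-v'\in\partial\Psi(v)\ \text{ a.e.},\qquad\Psi(v)\in L^1_{\rm loc}([0,\infty)).$$
Since $\Psi$ is a seminorm on $V$,
$$\langle\xi,v\rangle=\delta\|\nabla v\|_p,\qquad|\langle\xi,\varphi\rangle|\le\delta\|\nabla\varphi\|_p\quad(\varphi\in V).$$
The Hahn–Banach theorem in $L^1(0,\infty;L^p)$ gives $\xi=-\operatorname{div}B$ with $\|B(t)\|_{p'}\le\delta$ a.e. Thus $w=w_0+\int_0^tv$ and $\sigma=S+B$ form a subsolution, and $w$ is locally absolutely continuous in $V$.

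Stop at the first time when $\|DW(\nabla w(t))-DW(\nabla w_0)\|_{p'}=\delta/4$. Until then $\|R(z)\|_{p'}\le3\delta/2$, and
$$\frac{d}{dt}E_w=\int(DW(\nabla w)-S)\cdot\nabla v\,dx-\delta\|\nabla v\|_p\le-\frac\delta2\|\nabla w'\|_p.$$
At the stopping time, restart the construction from the current data, and repeat.

The energy is bounded below, so the whole curve $\nabla w$ has finite length in $L^p$. If there were infinitely many stopping times $t_j$, then $\nabla w(t_j)$ would converge in $L^p$, and $DW(\nabla w(t_j))$ would converge in $L^{p'}$. This contradicts the stopping rule. Hence some stage lasts forever. ∎

**Lemma 3.** *For all data and all $\delta>0$, there is a subsolution $z\in C([0,\infty);Y)$ with*
$$R(z(0))=0,\qquad\|R(z(t))\|_{p'}\le\delta,\qquad E(z(t))\le E(z(s))+\delta\quad(0\le s\le t).$$

*Proof.* Put $z_{\rm in}=(w_1,\nabla w_0,DW(\nabla w_0))$. For small $\eta>0$ and $j\ge0$, let $z^j$ be given by Lemma 2 with parameter $\delta_j=2^{-j}\eta$. Choose $t_j>0$, with $t_{j+1}\le t_j/4$, so that both $z^j$ and $z^{j+1}$ are within $3\delta_j$ of $z_{\rm in}$ a.e. on $(0,2t_j)$.

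Use $z^0$ on $[2t_0,\infty)$ and $z^{j+1}$ on $[2t_{j+1},t_j]$. On $[t_j,2t_j]$, glue $z^{j+1}$ to $z^j$ with a cutoff of the form $\chi(t/t_j)$. On that interval,
$$\|w^j-w^{j+1}\|_2+\|(\Sigma^j-\Sigma^{j+1})'\|_{p'}\le C\delta_jt_j,\qquad\|\Sigma^j-\Sigma^{j+1}\|_{p'}\le C\delta_jt_j^2.$$
By (5), the resulting subsolution is within $C\delta_j$ of $z_{\rm in}$ a.e. on $(0,2t_j)$. It is therefore within $C\eta$ of $z^0$ a.e., and it has essential limit $z_{\rm in}$ at $0$. Its components $(v,F)$ are continuous.

Now apply Lemma 1. By the continuity of $(v,F)$, a sufficiently small $\gamma$ changes $(v,F)$ by at most $\eta$, and increases the essential supremum of $\|R\|_{p'}$ by at most $\eta$. Since $z^0$ is bounded in $Y$ uniformly for $\eta\le1$, the lemma follows for small $\eta$. ∎

## 4. Laminates and waves

### Laminates

Let $\Lambda=\{(v,F,\sigma)\in Z:Q=0,\ F\ne0\}$. We define *laminates* inductively. A Dirac mass is a laminate. If $\nu^-$ is a laminate with barycenter $z^-$, and if $z^+-z^-\in\Lambda$ and $0<\lambda<1$, then $\lambda\delta_{z^+}+(1-\lambda)\nu^-$ is a laminate.

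The quadratic form $Q$ is affine along directions in $\Lambda$. Hence every laminate $\nu$ with barycenter $z$ satisfies
$$\langle\nu,Q\rangle=Q(z).\tag{6}$$

Below, $\mu$ always denotes a finitely supported probability measure on $\mathbb R^n$. Put
$$F_\mu=\int A\,d\mu,\qquad\sigma_\mu=\int DW(A)\,d\mu.$$
Call an atom $A$ of $\mu$ *removable* if $(A-F_\mu)\cdot(DW(A)-\sigma_\mu)>0$. Removing an atom means deleting it and renormalizing the measure.

**Lemma 4.** *Suppose $\mu$ can be reduced to a Dirac mass by successively removing removable atoms. Then, for every $v\in\mathbb R$, there is a laminate supported in $\Gamma$ with barycenter $z=(v,F_\mu,\sigma_\mu)$ and $F$-marginal $\mu$.*

*Proof.* This is clear for a Dirac mass. Otherwise, let $A$ be the first atom removed and $\lambda$ its mass. Put
$$z^+=\Bigl(v+\sqrt{(A-F_\mu)\cdot(DW(A)-\sigma_\mu)},\ A,\ DW(A)\Bigr),\qquad z^-=\frac{z-\lambda z^+}{1-\lambda}.$$
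Then $z^+-z^-=(z^+-z)/(1-\lambda)\in\Lambda$. Apply induction to $z^-$ and the remaining measure. ∎

The next lemma is the only place where $p\ne2$ is used.

**Lemma 5.** *For each $M_0\ge2$ there is $M$ with the following property. If $r>0$, $r\ge\kappa$, $|F|\le r$ and $|\sigma|\le r^{p-1}$, then $(F,\sigma)=(F_\mu,\sigma_\mu)$ for some $\mu$ supported in $\{M_0r\le|A|\le Mr\}$.*

*Proof.* Let $S(A)=r^{1-p}DW(rA)$. For $|A|=L$ large, we have $|S(A)|\le C_1L^{p-1}$ and $A\cdot S(A)\ge c_1L^p$, uniformly in $r$. For a unit vector $(a,b)\in\mathbb R^{2n}$, set
$$m(L)=\max_{|A|=L}\bigl(a\cdot A+b\cdot S(A)\bigr).$$
Taking $A$ in the direction of $a$, and then of $b$, gives
$$m(L)\ge L|a|-C_1L^{p-1}|b|,\qquad m(L)\ge c_1L^{p-1}|b|-L|a|.$$
Since $p\ne2$, there is $\ell>0$ with $c_1\ell^{p-2}=2C_1+1$. Then
$$2m(L)+\ell^{-1}m(\ell L)\ge L|a|+L^{p-1}|b|.$$
Fix $L$, independent of $r$, so large that $\min\{L,\ell L\}\ge M_0$ and $\max\{m(L),m(\ell L)\}\ge2$ for all unit $(a,b)$.

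The convex hull of $\{(A,S(A)):|A|\in\{L,\ell L\}\}$ is compact, and its support function is at least $2$ on unit vectors. It therefore contains the ball of radius $2$, and in particular the point $(F/r,\sigma/r^{p-1})$. Rescaling gives $\mu$. ∎

**Lemma 6.** *Every $z\in Z$ is the barycenter of a laminate $\nu$ supported in $\Gamma$ such that*
$$\langle\nu,N(\cdot-z)\rangle\le C\,|R(z)|\,(N(z)+\kappa)^{1/p}.$$

*Proof.* Write $z=(v,F,\sigma)$ and $R=R(z)$. We may assume $R\ne0$. Then $r=(N(z)+\kappa)^{1/p}$ is positive, $|F|\le r$, and $|DW(F)|+|R|\le Cr^{p-1}$.

By (W), we can fix $M_0\ge2$ so that, for every $\varrho>0$ with $\varrho\ge\kappa$,
$$(A-\hat F)\cdot(DW(A)-\hat\sigma)>0\quad\text{if }|A|\ge M_0\varrho,\ |\hat F|\le\varrho,\ |\hat\sigma|\le\varrho^{p-1}.\tag{7}$$
Let $M$ be given by Lemma 5. For a large constant $K$, set
$$\varrho=Kr,\qquad\theta=2|R|/\varrho^{p-1}\le CK^{1-p}.$$
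Lemma 5, at scale $\varrho$, gives $\mu_1$ with $(F_{\mu_1},\sigma_{\mu_1})=(F,DW(F)+R/\theta)$. Put $\mu=(1-\theta)\delta_F+\theta\mu_1$. Then $(F_\mu,\sigma_\mu)=(F,\sigma)$.

Any measure $\hat\mu$ obtained from $\mu$ by removing atoms of $\mu_1$ has mass at least $1-\theta$ at $F$. Hence
$$|F_{\hat\mu}|\le(K^{-1}+\theta M)\varrho,\qquad|\sigma_{\hat\mu}|\le C(K^{1-p}+\theta M^{p-1})\varrho^{p-1}.$$
For large $K$, (7) shows that the atoms of $\mu_1$ can be removed one after another. Lemma 4 gives $\nu$, and
$$\int\bigl(|\hat F-F|^p+|\hat\sigma-\sigma|^{p'}\bigr)\,d\nu(\hat z)\le C\theta\varrho^p+|R|^{p'}\le C|R|r.$$
Finally, (6) gives $\int(\hat v-v)^2\,d\nu=\int(\hat F-F)\cdot(\hat\sigma-\sigma)\,d\nu$. Young's inequality completes the proof. ∎

### Waves

A *wave* in an open set $U\subset\mathbb R^{1+n}$ is a field $\zeta=(u_t,\nabla u,\tau)$ with $u,\tau\in C_c^\infty(U)$ and $u_{tt}=\operatorname{div}\tau$. Adding a wave in $(0,\infty)\times\Omega$ to a subsolution gives a subsolution with the same data.

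Write $U_t=\{x:(t,x)\in U\}$. Call a bounded open set $U$ *good* if $|(\partial U)_t|=0$ for every $t$. Finite unions of balls are good, and so are cubes with no face perpendicular to the time axis.

**Lemma 7.** *Let $\nu$ be a laminate with barycenter $z$. There is $C_\nu$ such that, for every good $U$, every $f\in C(Z;\mathbb R^2)$ and every $\eta>0$, some wave in $U$ satisfies $|u|\le\eta$, $|\zeta|\le C_\nu$ and*
$$\sup_t\Bigl|\int_{U_t}f(z+\zeta(t,x))\,dx-|U_t|\,\langle\nu,f\rangle\Bigr|\le\eta.$$

*Proof.* We argue by induction, taking $\zeta=0$ for a Dirac mass. Let $\nu=\lambda\delta_{z^+}+(1-\lambda)\nu^-$, and let $\bar z=z^+-z^-=(\bar v,\bar F,\bar\sigma)\in\Lambda$.

Put $a=\bar F/|\bar F|^2$, and write $\partial_a$, $\partial_{\bar\sigma}$ for spatial directional derivatives. For every smooth $\Phi$, the functions
$$u=\partial_a\Phi,\qquad\tau=a\,\Phi_{tt}+\bar\sigma\,\partial_a^2\Phi-a\,\partial_{\bar\sigma}\partial_a\Phi$$
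satisfy $u_{tt}=\operatorname{div}\tau$.

Fix a small $\beta>0$. Choose a smooth 1-periodic function $h$ with mean zero and values in $[-\lambda,1-\lambda]$. We require $h=1-\lambda$ on an open interval $I^+$ of length at least $\lambda-\beta$, and $h=-\lambda$ on an open interval $I^-$ of length at least $1-\lambda-\beta$. Let $H$ be periodic with $H''=h$.

The functions $t\mapsto|\{x:\operatorname{dist}((t,x),\partial U)\le d\}|$ are upper semicontinuous and decrease to zero as $d\downarrow0$. By Dini's theorem they converge uniformly. So there is a finite union of balls $U'\Subset U$ with $|(U\setminus U')_t|\le\beta$ for all $t$.

Take $\chi\in C_c^\infty(U;[0,1])$ equal to $1$ on $U'$, and set
$$\Phi=k^{-2}\chi H(k\phi),\qquad\phi=\bar vt+\bar F\cdot x.$$
Since $\bar v^2=\bar F\cdot\bar\sigma$, the corresponding wave is $\chi h(k\phi)\bar z+O(1/k)$, with no error term on $U'$. Also $u=O(1/k)$. Adding this wave to $z$ gives the value $z^\pm$ on the set
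$$U^\pm=U'\cap\{k\phi\in I^\pm+\mathbb Z\}.$$
These sets are good, because $\bar F\neq0$.

As $k\to\infty$, the functions $x\mapsto\mathbf 1_{I^\pm+\mathbb Z}(k\phi(t,x))$ converge weakly-* to $|I^\pm|$, uniformly in $t$. Since $U'$ is good, $t\mapsto\mathbf 1_{U'_t}$ is continuous in $L^1$ and has compact range. Therefore $|U^\pm_t|\to|I^\pm||U'_t|$ uniformly in $t$.

Fix a large $k$, and add a wave in $U^-$ given by the induction hypothesis for $\nu^-$. The sum is bounded by $C_\nu=C_{\nu^-}+|\bar z|+1$. The slices of $U\setminus(U^+\cup U^-)$ have measure $O(\beta)$, so the estimate follows for small $\beta$. ∎

**Lemma 8.** *Let $0<a<b$, $J=[a/2,b+1]$ and $z\in C(J;Y)$. Let $K_0\subset\Omega$ be compact and $\eta>0$. There are finitely many disjoint good cubes $U\subset J\times\Omega$ of diameter at most $\eta$, and a function $z^\circ$ equal to a constant $z_U$ on each cube, such that:*

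- *$\sup_{t\in J}\|z^\circ(t)-z(t)\|_Y\le\eta$;*
- *for each $t\in[a,b]$, the set $\Omega\setminus\bigcup U_t$ meets $K_0$ in a null set, $z^\circ(t)=0$ a.e. on it, and its measure is at most $\eta$ if $\kappa=1$.*

*Proof.* Approximate $z$ in $C(J;Y)$ by a continuous function supported in $J\times K$, with $K_0\subset K\subset\Omega$ and $K$ compact. If $\kappa=1$, enlarge $K$ so that $|\Omega\setminus K|\le\eta$. Take a fine rotated cubical grid with no face perpendicular to the time axis, and keep the cubes whose closures meet $[a,b]\times K$. On each of them, replace the continuous function by its value at the center. ∎

## 5. Proof of Theorem A

**Lemma 9.** *For each $M$ there is $C_M$ with the following property. Let $0<\delta\le1$, and let $z\in C([0,1];Y)$ satisfy*
$$\|z(t)\|_Y\le M,\qquad\|R(z(t))\|_{p'}\le\delta,\qquad R(z(0))=0.$$
*For every $\delta'>0$ there is a wave $\zeta$ in $(0,\infty)\times\Omega$ such that, for all $t\in[0,1]$,*
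$$\int N(\zeta(t))\,dx\le C_M\delta,\qquad\|R(z(t)+\zeta(t))\|_{p'}\le\delta'.$$

*Proof.* Extend $z$ by $z(1)$ for $t>1$. Choose $a\in(0,1)$ with $\|R(z)\|_{p'}\le\delta'/2$ on $[0,a]$, and apply Lemma 8 with $b=1$.

On each cube, take the laminate of Lemma 6 with barycenter $z_U$. Apply Lemma 7 with $f=(N(\cdot-z_U),|R|^{p'})$, choosing errors whose sum over all cubes is at most $\eta$. Let $\zeta$ be the sum of these waves. It vanishes for $t\le a/2$.

For $t\in[a/2,1]$ and small $\eta$, Hölder's inequality gives
$$\int N(\zeta(t))\,dx\le C\|R(z^\circ(t))\|_{p'}\Bigl(\int_\Omega(N(z^\circ(t))+\kappa)\,dx\Bigr)^{1/p}+\eta\le C_M\delta.$$
The laminates are supported in $\Gamma$, so
$$\int|R(z^\circ+\zeta)|^{p'}dx\le\eta+\int_{\Omega\setminus\bigcup U_t}|R(z^\circ)|^{p'}dx.$$
As $\eta\to0$, the last integral is at most $(\delta'/2)^{p'}+o(1)$ for $t\le a$. It is at most $C\eta$ for $t\ge a$, since $|R(0)|\le C\kappa$.

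The waves are bounded in $Y$ independently of $\eta$. Uniform continuity of $R$ on bounded sets therefore lets us replace $z^\circ$ by $z$ with an error $o(1)$. ∎

*Proof of Theorem A.* Take the subsolution of Lemma 3 with $\delta\le1$. Its norm in $Y$ is at most $M-1$, where $M$ is independent of $\delta$. Put $\delta_k=2^{-k}\delta$ and $\beta=1/\max\{p,p'\}$.

Apply Lemma 9 repeatedly on $[0,1]$, reducing the error from $\delta_k$ to $\delta_{k+1}$ at step $k$. The $k$-th wave has norm at most $C\delta_k^\beta$ in $C([0,1];Y)$. For small $\delta$, these norms sum to at most $C\delta^\beta\le1$, so the bound $M$ persists.

The subsolutions converge in $C([0,1];Y)$ to a subsolution with the same data and $R=0$. This is a strongly continuous weak solution on $[0,1]$, and $E_w(t)\le E_w(s)+C\delta^\beta$ for $s\le t$.

Choose $\delta$ so that this error is at most $\varepsilon/2$. Repeat the construction on $[j,j+1]$, starting from the data reached at time $j$, with error at most $2^{-j-1}\varepsilon$. Concatenation proves the theorem. ∎

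## 6. The relaxed energy

From now on $W\ge0$ is strictly convex, so $DW(0)=0$. Write
$$W(A|F)=W(A)-W(F)-DW(F)\cdot(A-F),\qquad g(A)=W(A)+\tfrac12A\cdot DW(A).$$
Define
$$G(F,\sigma)=\inf\Bigl\{\int g\,d\mu:(F_\mu,\sigma_\mu)=(F,\sigma)\Bigr\},$$
$$e(z)=G(F,\sigma)+\tfrac12Q(z),\qquad\mathcal E(z)=\int_\Omega e(z)\,dx.$$
The function $G$ is convex, and Lemma 5 gives $0\le G\le C(|F|^p+|\sigma|^{p'}+\kappa)$. Hence $e$ is continuous. The functional $\int G\,dx$ is convex and bounded on bounded subsets of $Y$. It follows that $\mathcal E$ is Lipschitz on bounded subsets of $Y$.

**Lemma 10.**

(a) *$e(z)\ge e_0(z)$, with equality exactly on $\Gamma$. Also $N(z)\le C(e(z)+\kappa)$.*

(b) *For every $s>e(z)$, there is a laminate supported in $\Gamma$ with barycenter $z$ and $\langle\nu,e_0\rangle=s$.*

*Proof.* Let $(F_\mu,\sigma_\mu)=(F,\sigma)$. Then
$$\int(A-F)\cdot(DW(A)-\sigma)\,d\mu=\tfrac12\iint(A-B)\cdot(DW(A)-DW(B))\,d\mu\,d\mu\ge0,\tag{8}$$
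with strict inequality unless $\mu$ is a Dirac mass. Therefore
$$\int g\,d\mu+\tfrac12Q(z)\ge\tfrac12v^2+\int W\,d\mu=e_0(z)+\int W(A|F)\,d\mu.$$
This proves $e\ge e_0$. It also proves the bound on $N$, because Jensen's inequality gives $|F|^p+|\sigma|^{p'}\le C(\int W\,d\mu+\kappa)$.

On $\Gamma$, the choice $\mu=\delta_F$ gives $e=e_0$. Conversely, if $e(z)=e_0(z)$, then $\int W(A|F)\,d\mu$ can be made arbitrarily small. Strict convexity and the growth bounds give, for each $\eta>0$,
$$|DW(A)-DW(F)|\le\eta+C_{\eta,F}W(A|F).$$
Integrating shows that $\sigma=DW(F)$.

For (b), (8) shows that every non-Dirac $\mu$ has a removable atom. Lemma 4 and (6) then give a laminate in $\Gamma$ with
$$\langle\nu,e_0\rangle=\int g\,d\mu+\tfrac12Q(z).$$
The measures $\mu$ with $(F_\mu,\sigma_\mu)=(F,\sigma)$ form a convex set, so these values form an interval with infimum $e(z)$. Lemma 5 with large $r$ shows that this interval is unbounded above. ∎

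**Lemma 11.** *Let $z_k=(v_k,F_k,\sigma_k)\in Y$, let $(v_k,F_k)\rightharpoonup(v,F)$ in $L^2\times L^p$, and put $z=(v,F,DW(F))$. If $\limsup\mathcal E(z_k)\le E(z)$, then $z_k\to z$ in $Y$.*

*Proof.* Consider the nonnegative functions
$$\begin{aligned}D_k&=\tfrac12|v_k-v|^2+W(F_k|F)+(e-e_0)(z_k)\\&=e(z_k)-e_0(z)-v(v_k-v)-DW(F)\cdot(F_k-F).\end{aligned}$$
The hypotheses give $\int D_k\to0$. Every subsequence thus has a further subsequence along which $D_k\to0$ a.e., with an integrable majorant.

Lemma 10(a) and Young's inequality give $N(z_k)\le C(D_k+N(z)+\kappa)$. For a.e. $x$, the sequence $z_k(x)$ is therefore bounded. By the first formula for $D_k$ and Lemma 10(a), its only cluster point is $z(x)$. Dominated convergence finishes the proof. ∎

In particular, for a weak solution, $(w,w')$ is strongly continuous wherever $E_w$ is continuous.

Call a subsolution *dissipative* if, for a.e. $t$, the relaxed energy $\mathcal E(z(t))$ is at most the energy of its data.

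**Lemma 12.** *Every datum has a dissipative subsolution.*

*Proof.* Theorem A gives solutions $w^k$, with states $z^k$, such that $\mathcal E(z^k(t))=E_{w^k}(t)\le E_0+1/k$. A subsequence converges weakly-* in $L^\infty(0,\infty;Y)$ to a state $z$. By (4), this is the state of a subsolution $(w,\sigma)$ with the same data.

We pass to the limit in $Q$ by a div–curl argument with truncation, as in [20]. By Rellich's theorem, we may assume $u^k=w^k-w\to0$ a.e. Put $T(s)=\max\{-1,\min\{s,1\}\}$ and $\chi_k=\mathbf 1_{\{|u^k|<1\}}$.

Let $0\le\phi\in C_c^\infty((0,\infty)\times\Omega)$. The function $\phi T(u^k)$ has compact support, time derivative in $L^2$ and gradient in $L^p$. We may therefore use it to test $u^k_{tt}=\operatorname{div}(\sigma^k-\sigma)$. This gives
$$\iint\phi\chi_kQ(z^k-z)=\iint T(u^k)\bigl((\sigma^k-\sigma)\cdot\nabla\phi-u^k_t\phi_t\bigr)\longrightarrow0.$$
Since $\chi_k\to1$ a.e., the fields $\hat z^k=z+\chi_k(z^k-z)$ converge weakly to $z$ on $\operatorname{supp}\phi$. Expanding the quadratic form now gives $\iint\phi Q(\hat z^k)\to\iint\phi Q(z)$.

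By convexity of $G$, and because $e\ge0$,
$$\iint\phi\,e(z)\le\liminf\iint\phi\,e(\hat z^k)\le\liminf\iint\phi\,\bigl(e(z^k)+(1-\chi_k)e(z)\bigr).$$
The contribution of $(1-\chi_k)e(z)$ tends to zero. Take $\phi=\phi_1(t)\phi_2(x)$ and let $\phi_2\uparrow1$ to obtain $\mathcal E(z(t))\le E_0$ a.e. ∎

**Proposition 13 (prescribed energy).** *Let $\Theta\in C([0,\infty))$. Suppose that a subsolution $z\in C((0,\infty);Y)$ satisfies $\mathcal E(z(t))<\Theta(t)$ for all $t>0$. Then infinitely many global weak solutions with the same data satisfy $E_w(t)=\Theta(t)$ for all $t>0$. They are strongly continuous for $t>0$, and also at $t=0$ if $\Theta(0)=E_0$.*

*Proof.* Let $X_0$ consist of the functions $w$ belonging to subsolutions with these data that satisfy the hypothesis. Let $X$ be its closure in $C([0,\infty);L^2)$, with the topology of locally uniform convergence. It is a nonempty complete metrizable space. It has no isolated points, since small waves can be added to any element of $X_0$.

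Lemma 10(a) bounds $(w,w',w'')$ in $V\times L^2\times V'$, uniformly on $X$ and locally uniformly in time. Consequently, $w^k\to w$ in $X$ and $t_k\to t$ imply
$$(w^k(t_k),(w^k)'(t_k))\rightharpoonup(w(t),w'(t))\quad\text{in }V\times L^2.$$
Thus $(w,t)\mapsto E_w(t)$ is lower semicontinuous, and $E_w(t)\le\Theta(t)$ for $w\in X$ and $t>0$. It follows that the sets
$$O_j=\{w\in X:E_w>\Theta-1/j\text{ on }[1/j,j]\},\qquad j\ge2,$$
are open.

*Each $O_j$ is dense.* Take $w\in X_0$, with state $z$. Set $[a,b]=[1/j,j]$ and $J=[a/2,b+1]$. Choose $0<d<1/j$ with $\Theta-\mathcal E(z)>d$ on $J$. Fix $0\le\psi\in C_c(\Omega)$ with $\int\psi=1$, and put
$$h(t,x)=\psi(x)\bigl(\Theta(t)-\mathcal E(z(t))-d\bigr)\ge0.$$
Apply Lemma 8 with $K_0=\operatorname{supp}\psi$. On each cube, Lemma 10(b) gives a laminate in $\Gamma$ with barycenter $z_U$, for which the common mean of $e$ and $e_0$ is arbitrarily close to $e(z_U)+\inf_Uh$. Apply Lemma 7 with $f=(e,e_0)$, and let $\zeta$ be the sum of the waves.

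Choose all errors sufficiently small, and recall that $e(0)=e_0(0)=0$. As $\eta\to0$ we obtain, uniformly in $t$,
$$\mathcal E(z^\circ+\zeta)\le\mathcal E(z^\circ)+\int h\,dx+o(1)=\Theta-d+o(1)\quad\text{on }J,$$
$$E(z^\circ+\zeta)=\mathcal E(z^\circ)+\int h\,dx+o(1)=\Theta-d+o(1)\quad\text{on }[a,b].$$
The first estimate and Lemma 10(a) bound $\zeta$ in $Y$. We may therefore replace $z^\circ$ by $z$ in both estimates. For small $\eta$, this shows $w+u\in X_0\cap O_j$. Lemma 7 also lets us make $\sup_t\|u(t)\|_2$ arbitrarily small. This proves density.

By Baire's theorem, $\bigcap O_j$ is dense in $X$, hence infinite. Every $w$ in it satisfies $E_w=\Theta$ on $(0,\infty)$. Approximate $w$ by elements $w^k\in X_0$, with stresses $\sigma^k$. Lemma 11 gives $\sigma^k(t)\to DW(\nabla w(t))$ in $L^{p'}$ for every $t>0$. Dominated convergence in (4) shows that $w$ solves (1). The continuity statements follow from Lemma 11. ∎

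We will use the following consequence.

**Continuation principle.** *Suppose that the data have energy $E_*<E_1$, and let $\tau>0$. Then there are global weak solutions of both of the following kinds:*

(a) *one that is strongly continuous for $t>0$, with $E_w(t)=E_1$ for all $t>0$;*

(b) *one that is strongly continuous for $t\ge0$, with $E_*\le E_w\le E_1$ and $E_w(t)=E_1$ for $t\ge\tau$.*

Indeed, Theorem A gives a strongly continuous solution $y$ with $E_y<E_1$. For (a), apply Proposition 13 to $y$ with $\Theta\equiv E_1$. For (b), use
$$\Theta=(1-\lambda)\max\{E_y,E_*\}+\lambda E_1,\qquad\lambda(t)=\min\{t/\tau,1\}.$$

## 7. Proof of Theorem B

Every subsolution satisfies $\frac{d^2}{dt^2}\|w\|_2^2=2\int Q(z)\,dx$, as one sees by mollifying in time. Therefore
$$\int_0^t(t-s)\,\mathcal E(z(s))\,ds=\int_0^t(t-s)\int_\Omega G(\nabla w,\sigma)\,dx\,ds+\tfrac14\Bigl(\|w(t)\|_2^2-\|w_0\|_2^2-2t\langle w_0,w_1\rangle\Bigr).\tag{9}$$
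The right side is a **convex** functional on the set of subsolutions with given data.

**Step 1: the first loss of energy.** Let $(w,\sigma)$ be a dissipative subsolution, with state $z$. Weak continuity gives $E_w(t)\le E_0$ for every $t$. Set
$$T_0=\inf\{t:E_w(t)<E_0\}.$$
For a.e. $t<T_0$ we have $E_0=E_w(t)\le\mathcal E(z(t))\le E_0$. By Lemmas 10 and 11, $w$ is a strongly continuous, energy-conserving weak solution on $[0,T_0)$.

If $T_0=\infty$, we are done. If $E_w(T_0)<E_0$, then $T_0>0$, and part (a) of the continuation principle with $E_1=E_0$ gives the required solution.

Otherwise $E_w(T_0)=E_0$, and $(w,w')$ is strongly continuous up to $T_0$. Translating time, we may assume $T_0=0$. There are then times $t_k\downarrow0$ with
$$d_k:=E_0-E_w(t_k)>0.$$

**Step 2: averaging restarted subsolutions.** Let $z^k$ equal $z$ up to time $t_k$, and continue it by a dissipative subsolution with data $(w(t_k),w'(t_k))$. Then $z^k$ is dissipative, and $\mathcal E(z^k)\le E_0-d_k$ a.e. after $t_k$.

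These subsolutions are uniformly bounded in $Y$, so $z^*=\sum_{k\ge1}2^{-k}z^k$ is a subsolution with the given data. Convexity in (9) gives
$$\int_0^t(t-s)\bigl(E_0-\mathcal E(z^*(s))\bigr)\,ds\ge m(t):=\tfrac12\sum_k2^{-k}d_k(t-t_k)_+^2.$$
The function $m$ is continuous and nondecreasing, with $m(0)=0$ and $m(t)>0$ for every $t>0$.

By Lemma 11, each $z^k$ has essential limit $z_{\rm in}=(w_1,\nabla w_0,DW(\nabla w_0))$ in $Y$ at $t=0$. Hence so does $z^*$.

**Step 3: an exact solution.** Let $L$ be a Lipschitz constant for $\mathcal E$ on the ball of radius $1+\operatorname{ess\,sup}\|z^*\|_Y$. Apply Lemma 1 to $z^*$ with $\gamma=\min\{t/2,\,1,\,m/(4L)\}$. We obtain $\tilde z\in C([0,\infty);Y)$ with $\tilde z(0)=z_{\rm in}$. Put
$$\Theta(t)=\mathcal E(\tilde z(t))+m(t),\qquad P(t)=\int_0^t(t-s)(E_0-\Theta(s))\,ds.$$
Then $\Theta$ is continuous and $\Theta(0)=E_0$. For $0<t\le1$,
$$P(t)\ge m(t)-L\int_0^t\gamma\,ds-\int_0^t(t-s)m(s)\,ds\ge\tfrac14m(t)>0.$$
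Proposition 13 gives a strongly continuous weak solution with energy $\Theta$.

**Step 4: returning to the initial energy.** We have $P\in C^2$ and $P(0)=P'(0)=0$. Since $P>0$ on $(0,1]$, there are arbitrarily small times $s_1$ with $P'(s_1)>0$. Apply the mean value theorem to $P'$ between its last zero before $s_1$ and $s_1$. This gives arbitrarily small times $t_*>0$ with
$$P'(t_*)>0,\qquad P''(t_*)=E_0-\Theta(t_*)>0.$$
Choose $t_*<\min\{1,\varepsilon\}$ so small that $|\Theta-E_0|\le\varepsilon$ on $[0,t_*]$.

Keep the solution of Step 3 up to $t_*$. Continue it by part (b) of the continuation principle, with $E_1=E_0$ and $\tau=\varepsilon-t_*$. The resulting solution $w$ has properties 2 and 3.

The function $\int_0^t(t-s)(E_0-E_w(s))\,ds$ equals $P$ on $[0,t_*]$. After $t_*$ it is convex, and it starts there with positive value and slope. This proves (3).

**Step 5: a dense set of data.** Fix any data. Theorem A and Proposition 13 give solutions $w^k$, strongly continuous for $t>0$, with the strictly decreasing energies
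$$E_{w^k}(t)=E_0+\frac1k\Bigl(1+\frac1{1+t}\Bigr),\qquad t>0.$$
The pairs $(w^k(1/k),(w^k)'(1/k))$ converge weakly to $(w_0,w_1)$, by the uniform Lipschitz bound in $L^2\times V'$. By that bound and Lemma 11, they converge strongly in $V\times L^2$.

Apply Proposition 13 to $w^k(\cdot+1/k)$, with the constant profile $\Theta\equiv E_{w^k}(1/k)$. Each of these pairs is then the datum of infinitely many strongly continuous, energy-conserving solutions. ∎

## 8. Weak–strong uniqueness

We check that the standard relative energy argument (see, for example, [21]) needs only (3).

Call a weak solution $\bar w$ on $[0,T]$ *strong* if $\bar w\in C^2([0,T];L^2)\cap C^1([0,T];V)$, if $\bar\sigma=DW(\nabla\bar w)\in C^1([0,T];L^{p'})$, and if for some $K\ge0$, almost everywhere and for all $A\in\mathbb R^n$,
$$\nabla\bar w'\cdot(DW(A)-\bar\sigma)-\bar\sigma'\cdot(A-\nabla\bar w)\le K\,W(A|\nabla\bar w).\tag{10}$$

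Suppose $W\in C^3$, $D^2W>0$, and $\nabla\bar w$, $\nabla\bar w'$ are bounded. Then (10) follows from Taylor's formula for bounded $A$, and from the growth bounds for large $A$. For $W=|A|^p/p$, the same argument and homogeneity give (10) whenever $|\nabla\bar w'|\le C|\nabla\bar w|$.

**Proposition 14.** *Let $W$ be as in Theorem B. A weak solution satisfying (3) coincides on $[0,T]$ with any strong solution having the same data.*

*Proof.* The strong solution conserves energy. Put
$$D(t)=\int\tfrac12|w'-\bar w'|^2+W(\nabla w|\nabla\bar w)\,dx=E_w(t)-E_0-B(t),$$
where
$$B=\langle\bar w',w'-\bar w'\rangle+\int\bar\sigma\cdot\nabla(w-\bar w)\,dx.$$
Using $\operatorname{div}\bar\sigma=\bar w''\in C([0,T];L^2)$, difference quotients show that $B$ is Lipschitz and that
$$-B'=\int\nabla\bar w'\cdot(DW(\nabla w)-\bar\sigma)-\bar\sigma'\cdot\nabla(w-\bar w)\,dx\le KD$$
almost everywhere. Since $B(0)=0$,
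$$D(t)\le E_w(t)-E_0+K\int_0^tD\,ds.$$
Integrate twice and use (3). The nonnegative function $y(t)=\int_0^t(t-s)D(s)\,ds$ then satisfies $y(t)\le K\int_0^ty\,ds$. Gronwall's lemma gives $y=0$, so $w=\bar w$. ∎
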